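# Mixing for the Ginzburg–Landau and Navier–Stokes equations perturbed by random kicks in a single direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complex Ginzburg–Landau equation in any dimension and the 2D Navier–Stokes system in a bounded domain. They are perturbed, periodically or at random times, by kicks $\xi_kh$, where $h$ is one fixed smooth function and $\xi_k$ are i.i.d. real random variables. We prove that, for a generic $h$, the stationary measure is unique for every viscosity and for every frequency and intensity of the kicks. The mixing is faster than any power of time. It is exponential for periodic kicks with bounded or Gaussian amplitudes.

## 1 Introduction

Let $D\subset\mathbb R^d$ be a bounded connected domain with smooth boundary. We deal with the complex Ginzburg–Landau (CGL) equation and the Navier–Stokes (NS) system,

$$\dot u-\nu\Delta u+i\beta|u|^2u=\eta(t,x),\qquad d\ge1,\tag{1.1}$$

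$$\dot u-\nu\Delta u+\beta(u\cdot\nabla)u+\nabla\pi=\eta(t,x),\quad \operatorname{div}u=0,\qquad d=2,\tag{1.2}$$

where $\nu,\beta>0$, $u|_{\partial D}=0$ and $u(0)=u_0$. The force is

$$\eta(t,x)=h(x)\sum_{k=1}^\infty\xi_k\,\delta(t-\tau_k),\qquad \tau_k=t_1+\dots+t_k.\tag{1.3}$$

The *profile* $h$ is deterministic. The real amplitudes $\xi_k$ and the waiting times $t_k$ form two independent i.i.d. sequences. The main examples are constant and exponentially distributed waiting times.

Our main result is Theorem 4.1. It provides a residual set of smooth profiles $h$ for which the system has a unique stationary measure and is mixing for **all** $\nu,\beta>0$.

The ergodicity of kicked dissipative PDEs was established in [5, 10, 14, 18]; see also the book [11]. Nersesyan [15] treated kicks at Poisson times and proved polynomial mixing for (1.1) with $d\le4$. These works require the kicks to be non-degenerate on all the determining modes, so the number of forced directions goes to infinity as $\nu\to0$.

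A number of forced directions independent of $\nu$ was reached by Hairer and Mattingly [7, 8] for white noise, and by Kuksin, Nersesyan and Shirikyan [9] for bounded coloured noise. Peng, Zhai and Zhang [16] obtained uniqueness for a class of Lévy noises with infinitely many jumps in each time interval. Forces localised in space are treated in [12, 19]. In all these papers the noise has infinitely many degrees of freedom per unit time, and they are used to control the linearised equation. For various low-dimensional forces, finite-dimensional projections of solutions have densities [1]. To our knowledge, for (1.1) and (1.2) with kicks of a fixed finite dimension, even the uniqueness of a stationary measure at small viscosity was open.

Two difficulties are specific to (1.3).

- On a finite time interval, the variations of the noise span a finite-dimensional space. The Malliavin matrix has finite rank, and the approximate controllability used in [7, 8, 9] fails.
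- Each kick supplies one scalar control, and no bound is imposed on the number of unstable directions.

Here is the idea of the proof. A coupling can be constructed unless the adjoint linearised equation has a non-zero solution $p_k$, of moderate growth, such that $\langle p_k,h\rangle=0$ at every kick. We show that such solutions are destroyed by perturbing $h$.

(i) By the multiplicative ergodic theorem, there are many variations of finitely many amplitudes whose effect dies out very fast. Each of them gives a linear constraint on those variations of $h$ under which $p_k$ can survive.

(ii) Generically, these constraints are independent. Small rapid oscillations in $h$ interact through the nonlinearity, so a variation of $h$ can imitate a kick $\xi^jg$ with $j$ arbitrarily large. Since the amplitudes are distinct, this allows us to vary different kicks separately.

(iii) The number of constraints can be made larger than the entropy of the set of all trajectories and adjoint solutions. Hence the bad profiles form a null set in a suitable finite-dimensional family.

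Step (iii) is in the spirit of Tsujii's generic transversality arguments [21] and uses a covering argument from the theory of attractors [13]. Producing new directions from the nonlinearity goes back to Agrachev and Sarychev [2]. The transfer from high to low frequencies in (ii) is the mechanism of [4] and of convex integration [6]. The coupling uses a transformation of the noise, as in [9, 19], and repeated trials, as in [15, 18].

The proof does not exhibit a particular profile. For Poisson times we obtain polynomial rates of all orders, as in [15], and do not claim an exponential one.

In Section 4 the theorem is reduced to two propositions. The first is proved in Section 5, and the second in Sections 6 and 7. The PDE estimates are proved in the Appendix.

### Notation

For the CGL equation, $X$ is the real Banach space of continuous functions $u:\bar D\to\mathbb C$ vanishing on $\partial D$. Its norm is $\|u\|=\sup|u|/\varphi$, where $\varphi=\cos(\varepsilon_0x_1)$ and $\varepsilon_0>0$ is so small that $\varphi\ge\frac12$ on $D$. We set

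$$X_+=X\cap C^1(\bar D),\qquad\mathcal T=\mathcal T_0=C_c^\infty(D,\mathbb C),\qquad\gamma=2.$$

For the NS system, $\mathcal T$ is the space of divergence-free fields in $C_c^\infty(D,\mathbb R^2)$, and $X$, $X_+$ are its closures in $L^2$ and $H^1$. We set

$$\mathcal T_0=\{\nabla^\perp\operatorname{div}f:\ f\in C_c^\infty(D,\mathbb R^2)\},\qquad\gamma=1.$$

In both cases the embedding $X_+\subset X$ is compact. The norm of $X_+$ is $\|\cdot\|_+$, and $B_R=\{u\in X:\|u\|\le R\}$. The space of profiles $\mathcal V$ is the closure of $\mathcal T$ in $C^\infty(\bar D)$. It is a Fréchet space, so its residual subsets are dense.

We write $\mathcal D(\zeta)$ for the law of $\zeta$, and $\mathcal N_t$ for the number of kicks in $(0,t]$. The dual-Lipschitz distance $\|\mu_1-\mu_2\|_{\mathcal L}^*$ is the supremum of $|\int f\,d(\mu_1-\mu_2)|$ over $f:X\to\mathbb R$ with $\sup|f|+\operatorname{Lip}f\le1$. The letters $C,c$ denote positive constants that may change from line to line.

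## 2 Preliminaries

Let $a=(\nu,\beta)$, and let $S_t=S_t^a:X\to X$ be the flow of the unforced equation. The constants in this section are uniform for $a$ in a compact subset of $(0,\infty)^2$. The letter $W$ stands for any quantity of the form

$$W=\exp\big(C(1+R)^C\big)\prod(t+t^{-1})^C,\tag{2.1}$$

where $R$ bounds the initial data and amplitudes in the statement, and the product is over the times ($t$, or $t$ and $t'$) occurring in it.

**Lemma 2.1.** *(i) For $t\ge0$,*

$$\|S_t(u)\|\le e^{-c_0t}\|u\|,\qquad\|DS_t(u)\|\le\exp(C\|u\|^2).\tag{2.2}$$

*(ii) The map $(a,t,u)\mapsto S_t^a(u)$ is $C^\infty$ for $t>0$. Each of its derivatives in $(a,u)$ is bounded by some $W$, and*

$$\|DS_t(u)y\|_+\le W\|y\|.\tag{2.3}$$

*(iii) If $u\in X_+$, $t>0$, and a functional $p$ in the range of $DS_t(u)^*$ vanishes on $\mathcal T_0$, then $p=0$.*

The next lemma is the only place where we need the equation to be nonlinear. After a small change of profile, a vector $g_N$ that does not depend on $\xi$ acts like a multiple of $\xi^\gamma g$.

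**Lemma 2.2.** *Let $h\in\mathcal T$, $g\in\mathcal T_0$, and let $b\ge3$ be an integer. There are $h_N\in\mathcal T$ and $g_N\in\mathcal T_0$, independent of $a$, such that $h_N\to h$ in $C^{b-1}(\bar D)$ and the map*

$$\mathcal E_N(w,\xi)=DS_t\big(S_{t'}(w)+\xi h_N\big)\Big[g_N-\frac\beta\nu\,\xi^\gamma g\Big]$$

*satisfies, for all $w\in X$, $\xi\in\mathbb R$, $t,t'>0$ and $N\ge1$,*

$$\|\mathcal E_N(w,\xi)\|+\|D\mathcal E_N(w,\xi)\|\le WN^{-1/2}.\tag{2.4}$$

*The constant in $W$ depends on $h,g,b$, but not on $N$.*

Both lemmas are proved in the Appendix. We also use the following consequence of the multiplicative ergodic theorem; see [3, Theorem 1.3].

**Lemma 2.3.** *Let $T_k$ be an ergodic stationary sequence of compact operators on a Banach space, with values in a norm-separable set, and let $\mathbb E\log^+\|T_0\|<\infty$. For every $K>0$, the space of vectors $y$ such that $\sup_ke^{Kk}\|T_{k-1}\cdots T_0y\|<\infty$ has, almost surely, a codimension bounded by a non-random number.*

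## 3 Associated Markov chain and existence of stationary measures

The following condition is assumed throughout.

**Condition 3.1.** *The variable $\xi_1$ has a density of bounded variation and finite moments of all orders, and $0$ belongs to the support of its law. The variable $t_1$ is positive, $\mathbb E|\log t_1|<\infty$, and $\mathbb Ee^{ct_1}<\infty$ for some $c>0$.*

For the exponential rate we shall need, in addition, that

$$t_1\ge c\ \text{ a.s.}\quad\text{and}\quad\mathbb Ee^{c\xi_1^2}<\infty\qquad\text{for some }c>0.\tag{3.1}$$

Let $u(t)$ be the right-continuous solution. Its values $u_k=u(\tau_k)$ form a Feller Markov chain:

$$u_k=S_{t_k}(u_{k-1})+\xi_kh.\tag{3.2}$$

We write $\omega=(\xi_k,t_k)_k$ for the noise and $\mathbb P$ for its law. Along a trajectory we set

$$J_k=DS_{t_{k+1}}(u_k),\qquad H_k=D^2S_{t_{k+1}}(u_k).$$

The operators $J_k$ are compact by (2.3).

**Lemma 3.2.** *Let $h\in\mathcal V$.*

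*(i) For $\alpha\ge1$ we have $\sup_k\mathbb E\|u_k\|^\alpha\le C_\alpha(1+\|u_0\|^\alpha)$. The laws of $u_k$, for $k\ge1$ and $u_0\in B_R$, form a tight family.*

*(ii) Let $u_k,u_k'$ be driven by the same noise, and let $T$ be the first $k$ at which both lie in $B_\delta$. Then $\mathbb Ee^{c(T+\tau_T)}\le C(1+\|u_0\|+\|u_0'\|)$, where $c,C$ depend on $\delta>0$.*

*(iii) A stationary measure exists. Any two-sided stationary trajectory satisfies, almost surely,*

$$\|u_k\|\le\|h\|\sum_{j\le k}|\xi_j|e^{-c_0(t_{j+1}+\dots+t_k)},\tag{3.3}$$

*and the right-hand side has finite moments of all orders.*

*Proof.* By (2.2), the norms are dominated by the scalar chain $r_k=e^{-c_0t_k}r_{k-1}+|\xi_k|\|h\|$. Since $\mathbb Ee^{-\alpha c_0t_1}<1$, Minkowski's inequality gives the moment bounds in (i) and (iii). By (2.3), $\|u_k\|_+$ is bounded in probability, which gives tightness.

The chain $r_k$ has the Lyapunov function $1+r$. As the amplitudes can be arbitrarily small, it goes from any bounded interval to $[0,\delta]$ in a fixed number of steps with probability bounded below. Hence $\mathbb Ee^{cT}\le C(1+r_0)$; see [18, Proposition 2.3]. Assertion (ii) follows, with a smaller $c$, from

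$$\mathbb Ee^{c(T+\tau_T)}\le\sum_k\mathbb P\{T=k\}^{1/2}\big(\mathbb Ee^{2c(1+t_1)}\big)^{k/2}.\tag{3.4}$$

The Bogolyubov–Krylov argument gives a stationary measure. To obtain (3.3), iterate the bound from time $j$ and let $j\to-\infty$. The term containing $\|u_j\|$ tends to zero in probability. ∎

## 4 Main result

**Theorem 4.1.** *Consider (1.1) or (1.2) with the force (1.3), under Condition 3.1. There is a residual set $\mathcal V_*\subset\mathcal V$ such that the following holds for every $h\in\mathcal V_*$ and all $\nu,\beta>0$.*

*(i) The chain (3.2) has a unique stationary measure $\mu$, and for any $\alpha\ge1$*

$$\|\mathcal D(u_k)-\mu\|_{\mathcal L}^*\le C_\alpha(1+\|u_0\|)\,k^{-\alpha},\qquad u_0\in X,\ k\ge1.$$

*(ii) If (3.1) holds, then*

$$\|\mathcal D(u_k)-\mu\|_{\mathcal L}^*\le C(1+\|u_0\|)\,e^{-ck}.$$

*(iii) If $t_1$ is exponentially distributed, then the Markov process $u(t)$ has a unique stationary measure $\tilde\mu$, and for any $\alpha\ge1$*

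$$\|\mathcal D(u(t))-\tilde\mu\|_{\mathcal L}^*\le C_\alpha(1+\|u_0\|)\,t^{-\alpha},\qquad t>0.$$

*The constants depend on $h,\nu,\beta$, but not on $u_0$.*

Multiplying the $\xi_k$ or the $t_k$ by a positive constant amounts to a change of $(\nu,\beta)$. Thus the same set $\mathcal V_*$ serves for all intensities and frequencies of the kicks.

For $1\le M\le\infty$, let $G_M$ be the set of pairs $(u_0,\omega)$ for which there are $p_k\in X^*$ with $\|p_0\|=1$ and

$$p_{k-1}=J_{k-1}^*p_k,\qquad\langle p_k,h\rangle=0,\qquad\|p_k\|\le e^{2k}\qquad\text{for }1\le k\le M.\tag{4.1}$$

These sets are closed and decrease to $G_\infty$. Indeed, one can pass to weak\* limits in (4.1). The equality $\|p_0\|=1$ is preserved because $J_0$ is compact and depends norm-continuously on $(u_0,\omega)$.

**Definition 4.2.** A profile $h$ is *stabilising* for $a$ if $(\mu\otimes\mathbb P)(G_\infty)=0$ for every stationary measure $\mu$ of (3.2).

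**Proposition 4.3.** *The profiles that are stabilising for all $a\in(0,\infty)^2$ form a residual set $\mathcal V_*\subset\mathcal V$.*

**Proposition 4.4.** *Let $h$ be stabilising for $a$. For any $u_0,u_0'\in X$ there are two sequences $(\xi_k,t_k)$ and $(\xi_k',t_k)$, each of law $\mathbb P$, and a random variable $\ell\ge0$ such that the corresponding solutions satisfy*

$$\|u(t)-u'(t)\|\le Ce^{-c(t+\mathcal N_t-\ell)}\quad\text{whenever }t+\mathcal N_t\ge\ell,\tag{4.2}$$

$$\mathbb E\,\ell^\alpha\le C_\alpha(1+\|u_0\|+\|u_0'\|)\quad\text{for all }\alpha\ge1.\tag{4.3}$$

*Under (3.1), inequality (4.3) also holds with $e^{c\ell}$ in place of $\ell^\alpha$.*

*Proof of Theorem 4.1.* **Step 1.** Treating the events $\{\ell\le k/2\}$ and $\{\ell>k/2\}$ separately, we obtain

$$\|\mathcal D(u_k)-\mathcal D(u_k')\|_{\mathcal L}^*\le C_\alpha(1+\|u_0\|+\|u_0'\|)\,k^{-\alpha}.\tag{4.4}$$

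Under (3.1), $k^{-\alpha}$ can be replaced by $e^{-ck}$. Every stationary measure has a finite first moment by (3.3). Integrating (4.4) in $u_0'$ against any of them proves (i) and (ii).

**Step 2.** The same argument gives (4.4) for $u(t),u'(t)$, with $t^{-\alpha}$ in place of $k^{-\alpha}$. For Poisson times, $u(t)$ is a Feller Markov process, and $\sup_t\mathbb E\|u(t)\|\le\|u_0\|+C$ by (2.2). Hence $\mathcal D(u(t))$ is Cauchy as $t\to\infty$. Its limit is stationary, has a finite first moment and does not depend on $u_0$. This gives (iii). ∎

**Remark 4.5.** The theorem also holds for the NS system on $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ with zero mean. One takes for $\mathcal T=\mathcal T_0=\mathcal V$ the space of all smooth divergence-free fields with zero mean, and restricts $N$ in Lemma 2.2 to multiples of $5$. The proofs are otherwise unchanged.

## 5 Proof of Proposition 4.3

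Fix an integer $r\ge2$, and set $\mathcal A=[1/r,r]^2$ and $\mathcal V_r=\{h\in\mathcal V:\|h\|<r\}$. It suffices to show that the profiles in $\mathcal V_r$ which fail to be stabilising for some $a\in\mathcal A$ form a meagre set. In this section the noise is indexed by $k\in\mathbb Z$.

### 5.1 Obstructions

Let $\rho_k(\omega)$ be the right-hand side of (3.3), with $r$ in place of $\|h\|$ and with $c_0$ valid on $\mathcal A$. Note that $|\xi_k|\le\rho_k$. Let $W_{C,k}$ be the quantity (2.1) with $R=\rho_{k-1}+\rho_k+\rho_{k+1}$ and the times $t_k,t_{k+1}$. Its logarithm is integrable.

We put $M_k=W_{C,k}$ with $C$ so large that $M_k$ bounds $\rho_k$ and $\rho_{k+1}$, as well as the derivatives of order at most three of $(a,u)\mapsto S^a_{t_{k+1}}(u)$ and the constant in (2.3) on $\mathcal A\times B_{\rho_k}$. Let $\kappa=1+4\,\mathbb E\log M_0$. By Birkhoff's theorem, almost surely

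$$\sup_ke^{-|k|}W_{C,k}<\infty\ \text{ for all }C\in\mathbb N,\qquad\sup_ne^{-\kappa n}\prod_{|k|\le2n}M_k<\infty.\tag{5.1}$$

By Lusin's theorem, there are increasing compact sets $\Omega_L$, with $\mathbb P(\Omega_L)\to1$, on which all $\rho_k$ are continuous, each supremum in (5.1) is bounded, and the numbers $|\xi_k|$ are pairwise distinct.

Set

$$\vartheta=e^{-4\kappa-13},\qquad K=4\kappa+21.\tag{5.2}$$

The embedding $X_+\to X$ and its adjoint $X^*\to X_+^*$ are compact. So there is $N_0$ such that, for either map, any set of diameter $\delta$ in the first space splits into $N_0$ parts of diameter at most $\vartheta\delta$ in the second. We fix an integer

$$m>6\log N_0+8\kappa+28.\tag{5.3}$$

**Definition 5.1.** An *$L$-obstruction* over $(h,\omega)\in\mathcal V_r\times\Omega_L$ consists of the following data.

(a) A parameter $a\in\mathcal A$ and a solution $(u_k)_{k\in\mathbb Z}$ of (3.2) with $\|u_k\|\le\rho_k$.

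(b) Functionals $p_k$, $k\ge0$, with $\|p_0\|=1$, satisfying (4.1) for $M=\infty$. We set $p_k=0$ for $k<0$.

(c) Triples $(v^i,y^i,q^i)$, $1\le i\le m$, where $v^1,\dots,v^m$ are orthonormal in $\mathbb R^L$. In each triple, $v_k=0$ for $k\notin[1,L]$, $y_k=0$ for $k\le0$, and the sequences $y_k\in X$, $q_k\in X^*$ satisfy, for all $k\in\mathbb Z$,

$$y_{k+1}=J_ky_k+v_{k+1}h,\qquad q_k=J_k^*q_{k+1}+\langle p_{k+1},H_k[y_k,\cdot\,]\rangle,\tag{5.4}$$

$$\|y_k\|+\|q_k\|\le Le^{-K|k|}.\tag{5.5}$$

Thus $y$ and $q$ are the variations of $u$ and $p$ caused by the variation $v$ of the amplitudes. To a triple we attach the functionals

$$\Lambda_j=\sum_{k\in\mathbb Z}\big(j\xi_k^{j-1}v_kp_k+\xi_k^jq_k\big)\in X^*,\qquad j\ge1.\tag{5.6}$$

Those of the $i$-th triple are denoted by $\Lambda_j^i$. Let $\mathcal O_L$ be the set of pairs $(h,\omega)$ over which there is an $L$-obstruction, and let

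$$\mathcal B_L=\big\{h\in\mathcal V_r:\ \mathbb P\{\omega:(h,\omega)\in\mathcal O_L\}\ge1/L\big\}.$$

**Lemma 5.2.** *Let $h^n\to h$ in $\mathcal V_r$. Any sequence of $L$-obstructions over $(h^n,\omega^n)$ has a subsequence converging to an $L$-obstruction over some $(h,\omega)$, in such a way that all $\Lambda_j^i$ converge weakly\*. In particular, $\mathcal O_L$ is closed in $\mathcal V_r\times\Omega_L$, and $\mathcal B_L$ is closed in $\mathcal V_r$.*

*Proof.* By (2.3), for each $k$ the vectors $u_k^n$ are bounded in $X_+$. Along a subsequence, $a^n$, $\omega^n$ and all the $u_k,J_k,H_k,v,y_k$ converge in norm, and $p_k,q_k$ converge weakly\*. All the relations pass to the limit, including $\|p_0\|=1$, as in Section 4. The series (5.6) converge uniformly by (5.1) and (5.5). The closedness of $\mathcal B_L$ follows from Fatou's lemma. ∎

**Lemma 5.3.** *If $h\in\mathcal V_r$ is not stabilising for some $a\in\mathcal A$, then $h\in\mathcal B_L$ for some $L$.*

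*Proof.* There is a two-sided stationary trajectory for which (a) holds almost surely and (b) holds with positive probability. On each ergodic component, apply Lemma 2.3 to the sequences $J_n,J_{n+1},\dots$ and $J_{-1}^*,J_{-2}^*,\dots$. Almost surely, there is $d_0<\infty$ bounding the codimensions of all the spaces

$$F_n=\Big\{y:\sup_ke^{(K+\kappa+2)k}\|J_{n+k-1}\cdots J_ny\|<\infty\Big\},\qquad F^*=\Big\{q:\sup_ke^{Kk}\|J_{-k}^*\cdots J_{-1}^*q\|<\infty\Big\}.$$

Suppose that (b) holds, and let $n=m+2d_0$. For $v\in\mathbb R^n$ define $y$ by (5.4). The requirement $y_n\in F_n$ imposes at most $d_0$ linear conditions on $v$. When it holds, (5.1) shows that the series

$$\langle q_k,z\rangle=\sum_{j\ge k}\langle p_{j+1},H_j[y_j,J_{j-1}\cdots J_kz]\rangle$$

converges, solves (5.4) and satisfies $\|q_k\|\le Ce^{-Kk}$ for $k\ge0$. The requirement $q_0\in F^*$ imposes at most $d_0$ further conditions and gives the decay for $k<0$.

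At least $m$ dimensions remain, so an $L$-obstruction exists for all sufficiently large $L$. The sets $\mathcal O_L$ increase with $L$, and the lemma follows. ∎

It remains to prove that each $\mathcal B_L$ has empty interior. From now on $L$ is fixed, and constants may depend on it.

### 5.2 Constraints on the profile

**Lemma 5.4.** *Consider two $L$-obstructions, over $(h,\omega)$ and $(h',\omega)$, and mark the data of the second by primes. Then*

$$|\langle\Lambda_1^i,h'-h\rangle|\le C|a'-a|+C\sum_{k\in\mathbb Z}e^{-(K-3)|k|}\delta_k^2,\qquad1\le i\le m,\tag{5.7}$$

*where $\delta_k=\|h'-h\|+\|u_k'-u_k\|+\|p_k'-p_k\|+\|p'_{k+1}-p_{k+1}\|$.*

*Proof.* Put $g=h'-h$ and $z_k=u_k'-u_k$, and omit the index $i$. For $k\ge0$ we have $\langle p'_{k+1},h\rangle=-\langle p'_{k+1},g\rangle$, whence

$$\langle p_k',y_k\rangle-\langle p'_{k+1},y_{k+1}\rangle=\langle p'_{k+1},(J_k'-J_k)y_k\rangle+v_{k+1}\langle p'_{k+1},g\rangle.$$

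The left-hand sides sum to zero, since $y_0=0$ and $K>2$. By Taylor's formula,

$$(J_k'-J_k)y_k=H_k[y_k,z_k]+O\big(M_k\|y_k\|(\|z_k\|^2+|a'-a|)\big),$$

$$z_{k+1}-J_kz_k=\xi_{k+1}g+O\big(M_k(\|z_k\|^2+|a'-a|)\big).$$

Let $\simeq$ denote equality up to an error bounded by the right-hand side of (5.7). We use the first formula, the bounds $M_k\le Ce^{|k|}$, $\|p_k'\|\le e^{2k}$ and (5.5), and then replace $p'$ by $p$. This gives

$$\sum_kv_k\langle p_k,g\rangle+\sum_k\langle p_{k+1},H_k[y_k,z_k]\rangle\simeq0.$$

By (5.4), the second sum equals

$$\sum_k\langle q_k-J_k^*q_{k+1},z_k\rangle=\sum_k\langle q_{k+1},z_{k+1}-J_kz_k\rangle\simeq\sum_k\xi_k\langle q_k,g\rangle.$$

Thus $\langle\Lambda_1,g\rangle\simeq0$. ∎

Fix a sequence $g^1,g^2,\ldots$ that is dense in $\mathcal T_0$ for the norm of $X$.

**Lemma 5.5.** *There is a residual set $\mathcal R\subset\mathcal V_r$ such that, for any $L$-obstruction over a pair $(h,\omega)$ with $h\in\mathcal R$, the functionals $\Lambda_1^1,\dots,\Lambda_1^m$ are linearly independent on $\mathcal T_0$.*

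*Proof.* **Step 1.** For $g\in\mathcal T_0$ and $j,n\ge1$, let $\mathcal U(g,j,n)$ be the set of $h\in\mathcal V_r$ for which there is $\tilde g\in\mathcal T_0$ such that

$$\Big|\langle\Lambda_j^i,\tilde g\rangle-\frac\beta\nu\langle\Lambda_{j+\gamma}^i,g\rangle\Big|<\frac1n\tag{5.8}$$

for all $i$, all $\omega\in\Omega_L$ and all $L$-obstructions over $(h,\omega)$. By Lemma 5.2, this set is open.

To see that it is dense, take $h\in\mathcal T\cap\mathcal V_r$, and let $h_N,g_N$ be given by Lemma 2.2. Consider an obstruction over $(h_N,\omega)$. Evaluate $\mathcal E_N$ at $w=u_{k-1}$, $\xi=\xi_k$, $t'=t_k$, $t=t_{k+1}$. With $f_k=g_N-\frac\beta\nu\xi_k^\gamma g$, we have

$$\mathcal E_N=J_kf_k,\qquad D\mathcal E_N[y_{k-1},v_k]=H_k[y_k,f_k]-\frac\beta\nu\gamma\xi_k^{\gamma-1}v_kJ_kg.$$

By (5.4) and (5.6), the difference in (5.8) for $\tilde g=g_N$ equals

$$\sum_k\Big(j\xi_k^{j-1}v_k\langle p_{k+1},\mathcal E_N\rangle+\xi_k^j\langle q_{k+1},\mathcal E_N\rangle+\xi_k^j\big\langle p_{k+1},D\mathcal E_N[y_{k-1},v_k]\big\rangle\Big).$$

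By (2.4), (5.1) and (5.5), this is $O(N^{-1/2})$ uniformly over the obstructions. Hence $h_N\in\mathcal U(g,j,n)$ for large $N$. Since $b$ in Lemma 2.2 is arbitrary, density follows. We set $\mathcal R=\bigcap_{l,j,n}\mathcal U(g^l,j,n)$.

**Step 2.** Take an obstruction with $h\in\mathcal R$. Suppose that a linear combination $(v,y,q)$ of its triples has $\Lambda_1=0$ on $\mathcal T_0$. We must show that $v=0$.

By (5.8), if $\Lambda_j$ vanishes on $\mathcal T_0$, then so does $\Lambda_{j+\gamma}$. Since $\gamma\in\{1,2\}$, $\Lambda_j$ vanishes on $\mathcal T_0$ for all odd $j$. By (5.1), $\sum_ke^{x|\xi_k|}\|q_k\|<\infty$ for every $x>0$. We may therefore sum the Taylor series of the sine:

$$x\sum_{k=1}^Lv_k\cos(x\xi_k)\langle p_k,g\rangle+\sum_{k\in\mathbb Z}\sin(x\xi_k)\langle q_k,g\rangle=0,\qquad x\in\mathbb R,\ g\in\mathcal T_0.$$

The second sum is bounded in $x$. So the first is an almost periodic function tending to zero, and it vanishes identically. The $|\xi_k|$ being distinct, $v_kp_k=0$ on $\mathcal T_0$ for each $k$.

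For $k\ge1$ we have $p_k\ne0$, because $p_0\ne0$. Also $p_k=J_k^*p_{k+1}$ and $u_k\in X_+$. By Lemma 2.1(iii), $p_k$ does not vanish on $\mathcal T_0$. Thus $v=0$. ∎

### 5.3 Counting the obstructions

Suppose that $\mathcal B_L$ has non-empty interior, and choose an interior point $h_*\in\mathcal R$.

**Step 1.** There are an integer $P$ and a neighbourhood of $h_*$ such that, for every obstruction with $h$ in that neighbourhood, the matrix $(\langle\Lambda_1^i,g^l\rangle)_{i\le m,\,l\le P}$ has an $m\times m$ minor of modulus at least $1/P$. Otherwise, Lemma 5.2 would produce an obstruction over $h_*$ with all minors zero, contrary to Lemma 5.5.

Let $I\subset\mathbb R^P$ be a cube centred at $0$, so small that

$$h(x)=h_*+\sum_{l\le P}x_lg^l$$

lies in that neighbourhood and in $\mathcal B_L$ for $x\in I$. We shall prove that, for each $\omega\in\Omega_L$, the set

$$I_\omega=\{x\in I:(h(x),\omega)\in\mathcal O_L\}$$

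has zero Lebesgue measure. By Fubini's theorem, this contradicts the inclusion $h(I)\subset\mathcal B_L$.

**Step 2.** Fix $\omega$ and a large $n$, and put $\varepsilon=\vartheta^n$. Cover $I$ by a grid of cubes of side $\varepsilon$, and $\mathcal A$ by a grid of squares of side $\varepsilon e^{-n}$. The number of squares is at most $Ce^{(8\kappa+28)n}$. Consider the obstructions over $(h(x),\omega)$ with $x$ in a given cube and $a$ in a given square. We claim that they split into at most $N_0^{6n}$ classes, in each of which

$$\delta_k\le Ce^{(2\kappa+6)n}\varepsilon\qquad\text{for }|k|<n.\tag{5.9}$$

Fix $a_*\in\mathcal A$ in the square. Suppose that in some class the vectors $u_k$ form a set of diameter at most $r_k$. Their images under $S^{a_*}_{t_{k+1}}$ have diameter at most $M_kr_k$ in $X_+$. After splitting the class into $N_0$ parts, we can therefore take

$$r_{k+1}=\vartheta M_kr_k+CM_k\varepsilon.$$

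We do this for $-2n\le k<2n$, starting from $r_{-2n}=2\rho_{-2n}\le Ce^{2n}$. By (5.1),

$$r_k\le Ce^{(\kappa+2)n}\varepsilon\qquad\text{for }-n\le k\le2n.$$

Next, for two obstructions in one class and $0\le k<2n$,

$$\|p_k-p_k'\|\le M_k\|p_{k+1}-p'_{k+1}\|_{X_+^*}+CM_ke^{4n}(r_k+\varepsilon).$$

We go backwards from $k=2n$, splitting each class into $N_0$ parts at each step. In every class, the functionals $p_k$ then form a set of diameter at most $s_k$, where

$$s_{2n}=2e^{4n},\qquad s_k=\vartheta M_ks_{k+1}+CM_ke^{(\kappa+6)n}\varepsilon.$$

By (5.1), $s_k\le Ce^{(2\kappa+6)n}\varepsilon$ for $0\le k\le n$. This proves (5.9).

**Step 3.** For $|k|\ge n$ we use the bound $\delta_k\le Ce^{2|k|}$. By (5.7), (5.9) and (5.2), two obstructions in one class satisfy

$$|\langle\Lambda_1^i,h'-h\rangle|\le C\big(\varepsilon e^{-n}+e^{(4\kappa+12)n}\varepsilon^2+e^{-(K-7)n}\big)\le C\varepsilon e^{-n},\qquad1\le i\le m.$$

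Fix the first obstruction and let the second vary. By Step 1, the points $x$ arising from one class occupy at most a fraction $Ce^{-mn}$ of the cube. Summing over the classes, squares and cubes, we get

$$\operatorname{Leb}(I_\omega)\le CN_0^{6n}e^{(8\kappa+28)n}e^{-mn}.$$

By (5.3), the right-hand side tends to zero as $n\to\infty$. Proposition 4.3 is proved. ∎

## 6 Coupling operators

In this section and the next, $a$ is fixed and $h$ is stabilising for $a$. Regard $u_n$ as a function of $u_0$, $\xi=(\xi_1,\dots,\xi_n)$ and the waiting times, and set

$$\Theta_n(u_0,\omega)=\sup_{\|z\|\le1}\ \inf_{v\in\mathbb R^n}\|(D_{u_0}u_n)z+(D_\xi u_n)v\|.$$

**Lemma 6.1.** *For any $R>0$, $\sup_{u_0\in B_R}\mathbb P\{\Theta_n\ge e^{-n}\}\to0$ as $n\to\infty$.*

*Proof.* By the Hahn–Banach theorem, $\Theta_n$ is the supremum of $\|p_0\|$ over sequences such that $\|p_n\|\le1$, $p_{k-1}=J^*_{k-1}p_k$ and $\langle p_k,h\rangle=0$ for $1\le k\le n$. For such a sequence put

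$$m_j=\max_{j\le k\le n}e^{-2(k-j)}\|p_k\|.$$

By (2.2), $m_j\le\exp(C\|u_j\|^2)\,m_{j+1}$. If $m_j>e^{-2}m_{j+1}$, then $m_j=\|p_j\|>0$. If also $j\le n-M$, this means that $u_j$ and the noise after time $j$ form a pair in $G_M$.

Let $\mathbf 1_j$ be the indicator of the event that $j>n-M$ or that this pair is in $G_M$. Then

$$\log\Theta_n\le-2n+\sum_{j<n}(2+C\|u_j\|^2)\mathbf 1_j.$$

The Chebyshev and Cauchy–Schwarz inequalities and Lemma 3.2(i) give

$$\mathbb P\{\Theta_n\ge e^{-n}\}\le C_R\Big(\frac Mn+(\mu_n\otimes\mathbb P)(G_M)\Big)^{1/2},\qquad\mu_n=\frac1n\sum_{j<n}\mathcal D(u_j).$$

Let $n\to\infty$ along any sequence, with $u_0\in B_R$ depending on $n$. A subsequence of $\mu_n$ converges to a stationary measure $\mu$. Since $G_M$ is closed, the upper limit of the right-hand side is at most $C_R(\mu\otimes\mathbb P)(G_M)^{1/2}$. This tends to zero as $M\to\infty$. ∎

For two trajectories write $\mathsf d_k=\|u_k-u_k'\|$ and $\zeta_k=C(\|u_k\|^2+\|u_k'\|^2)$, with $C$ from (2.2). The free flow after the $k$-th kick multiplies the distance by at most $e^{\zeta_k}$.

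**Lemma 6.2.** *Let $\mathcal K\subset X$ be compact, and suppose that*

$$\mathbb P\{\Theta_n(u_0,\cdot)\ge e^{-n}\}<\varepsilon\qquad\text{for all }u_0\in\mathcal K.\tag{6.1}$$

*There are $C_n,\delta_n>0$ with the following property. If $u_0\in\mathcal K$ and $\mathsf d_0\le\delta_n$, there is a coupling $(\xi_k,t_k)_{k\le n}$, $(\xi_k',t_k)_{k\le n}$ of two copies of the noise, measurable in $(u_0,u_0')$, and there are events $\mathcal M,\mathcal G$ such that*

$$\mathbb P(\mathcal M)\le C_n\mathsf d_0,\qquad\mathbb P(\mathcal G)\ge1-\varepsilon,$$

*and, outside $\mathcal M$,*

$$|\xi'-\xi|\le C_n\mathsf d_0,\qquad\mathsf d_n\le2\mathsf d_0\exp\Big(-n\mathbf 1_{\mathcal G}+\mathbf 1_{\mathcal G^c}\sum_{k<n}\zeta_k\Big).\tag{6.2}$$

*Proof.* **Step 1.** Here $\omega\in(\mathbb R\times(0,\infty))^n$. Suppose that $\Theta_n(u_0,\omega)<e^{-n}$. As $D_{u_0}u_n$ is compact, there is a finite-valued Borel map $v:B_1\to\mathbb R^n$ with

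$$\sup_{\|z\|\le1}\|(D_{u_0}u_n)z+(D_\xi u_n)v(z)\|<e^{-n}.\tag{6.3}$$

The same map works in a neighbourhood of $(u_0,\omega)$.

Given $u_*\in\mathcal K$, take a compact set $\mathcal G\subset\{\Theta_n(u_*,\cdot)<e^{-n}\}$ of probability at least $1-\varepsilon$. A partition of unity gives finitely many smooth compactly supported functions $\chi_i(\omega)\ge0$, with $\sum\chi_i\le1$ everywhere and $\sum\chi_i=1$ on $\mathcal G$. It can be chosen so that (6.3) holds with some map $v_i$ for all $\omega\in\operatorname{supp}\chi_i$ and all $u_0$ in a neighbourhood of $u_*$. Finitely many such neighbourhoods cover $\mathcal K$, so it suffices to work in one of them.

We may assume $\mathsf d_0>0$. Put

$$\Psi(\xi)=\xi+\mathsf d_0\sum_i\chi_i(\omega)\,v_i\Big(\frac{u_0'-u_0}{\mathsf d_0}\Big),$$

and suppose that $\xi'=\Psi(\xi)$. On the union of the supports of the $\chi_i$, Taylor's formula gives

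$$\mathsf d_n\le\mathsf d_0\Big(e^{-n}\sum_i\chi_i+\Big(1-\sum_i\chi_i\Big)\|D_{u_0}u_n\|\Big)+C_n\mathsf d_0^2.$$

Elsewhere $\xi'=\xi$. In both cases (6.2) holds if $\delta_n$ is small.

**Step 2.** Fix the waiting times. For small $\delta_n$, the map $\Psi$ is a diffeomorphism of $\mathbb R^n$ with $\|\Psi-\mathrm{id}\|_{C^1}\le C_n\mathsf d_0$. The density $\varrho$ of $\xi$ has bounded variation, so the variational distance between the laws of $\xi$ and $\Psi(\xi)$ is at most

$$\|\varrho-(\varrho\circ\Psi)\det D\Psi\|_{L^1}\le C_n\mathsf d_0.$$

Conditionally on the waiting times, let $\xi'$ have density $\varrho$ and be maximally coupled with $\Psi(\xi)$. This coupling is given by explicit formulas in the densities, hence is measurable in all parameters. We take $\mathcal M=\{\xi'\ne\Psi(\xi)\}$. ∎

## 7 Proof of Proposition 4.4

We build the two noises by concatenating common steps and blocks from Lemma 6.2. The choice of each piece depends only on the past, so each of the two noises has law $\mathbb P$. The *length* of a piece is its duration plus its number of kicks.

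**Step 1. Cycles.** Let $\varepsilon>0$. By Lemma 3.2(i), there is a compact set $\mathcal K$ with $\mathbb P\{u_1\in\mathcal K\}\ge1-\varepsilon$ for all $u_0\in B_1$. By Lemma 6.1, (6.1) holds for all large $n$.

A *cycle* starts from two points of $B_1$ at a sufficiently small distance $\mathsf d$ and has three parts:

(a) one step with common noise;

(b) $n$ steps coupled by Lemma 6.2 if the first trajectory is in $\mathcal K$, and otherwise $n$ common steps, in which case neither $\mathcal M$ nor $\mathcal G$ occurs;

(c) common steps until both trajectories are in $B_1$.

Let $Z'$ be the sum of the $\zeta_k$ over the steps of (b), let $Z''$ be their sum over the steps of (a) and (c), and set

$$Z=Z'+Z'',\qquad Y=\log2+Z''-n\mathbf 1_{\mathcal G}+Z'\mathbf 1_{\mathcal G^c}.$$

We have $\mathbb P(\mathcal M)\le C_n\mathsf d$. Outside $\mathcal M$, the distance is at most $e^Y\mathsf d$ at the end of the cycle, and at most $C_ne^Z\mathsf d$ throughout it.

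Each component is a trajectory of (3.2) issued from $B_1$. Lemma 3.2(i), (ii) and the Cauchy–Schwarz inequality therefore give $\mathbb E(Z')^2\le C_0^2n^2$ and $\mathbb EZ''\le C_0$, with $C_0$ independent of $\varepsilon$ and $n$. Thus

$$\mathbb EY\le\log2+C_0-(1-2\varepsilon)n+C_0n\sqrt{2\varepsilon}.$$

We fix $\varepsilon$, and then $n$, so that $\mathbb EY\le-2$.

By Lemma 3.2, uniformly in the starting points, $Y$ and $Z$ have bounded moments of all orders, and the length $\sigma$ of the cycle has a bounded exponential moment. Fix $C_1$ with $\mathbb E\sigma\le C_1-1$.

Under (3.1), each component satisfies $\sum_{k\le j}\|u_k\|^2\le C(1+\sum_{k\le j}\xi_k^2)$ with its own amplitudes. Arguing as in (3.4), we see that $Y$ and $Z$ then have bounded exponential moments.

**Step 2. Trials.** Let $b$ be large. A *trial* begins with common steps until both trajectories are in the ball of radius $\frac12e^{-3b}$. It continues with cycles $j=1,2,\dots$. It *fails*, and is stopped, at the end of the first cycle $j$ in which $\mathcal M$ occurs or one of the following inequalities holds:

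$$\sum_{i\le j}Y_i>b-j,\qquad Z_j>b+\frac j2,\qquad\sum_{i\le j}\sigma_i>b+C_1j.\tag{7.1}$$

If cycle $j$ takes place, it starts at a distance at most $e^{1-2b-j}$. So it is well defined, and $\mathcal M$ has probability at most $Ce^{-2b-j}$.

The first or third inequality in (7.1) requires a martingale with $j$ increments, whose moments are uniformly bounded, to exceed $b+j$. By the Burkholder and Chebyshev inequalities,

$$\mathbb P\{\text{the trial fails at cycle }j\}\le C_\alpha(b+j)^{-\alpha}\qquad\text{for all }\alpha\ge1.\tag{7.2}$$

Under (3.1), the exponential Chebyshev inequality improves this to $Ce^{-c(b+j)}$. We fix $b$ so that a trial fails with probability at most $\frac12$.

**Step 3.** A failed trial ends with both trajectories in $B_1$, and we then start a new one. Let $\ell$ be the total length elapsed before the first cycle of the successful trial. During the $j$-th cycle of that trial, the distance is at most $Ce^{-j/2}$, and $t+\mathcal N_t-\ell\le b+C_1j$. This proves (4.2).

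Let $\ell_i$ be the contribution of the $i$-th trial to $\ell$. By Lemma 3.2(ii), (7.2) and the Cauchy–Schwarz inequality, $\mathbb E\ell_1^\alpha\le C_\alpha(1+\|u_0\|+\|u_0'\|)$, and the conditional moments of $\ell_i$, $i\ge2$, are uniformly bounded. The $i$-th trial takes place with probability at most $2^{1-i}$, so Minkowski's inequality gives (4.3).

Under (3.1) the same bounds hold for $e^{c\ell_i}$. For small $c$ and $i\ge2$, the conditional expectation of $e^{c\ell_i}\mathbf 1_{\{\text{trial }i\text{ fails}\}}$ is at most $\frac34$. Summing a geometric series gives the exponential bound. ∎

**Remark 7.1.** The stabilising property was used only through (6.1) for one value of $n$. The objects $C_0,\varepsilon,\mathcal K$ can be chosen locally uniformly in $(a,h)$, and the probability in (6.1) is upper semicontinuous in $(a,h,u_0)$. Hence, for $(\nu,\beta)$ in any given compact set, the conclusions of Theorem 4.1 hold on an open dense set of profiles.

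## 8 Appendix

We write the unforced equation as $\dot u=\nu\Pi\Delta u+\beta F(u)$. For CGL, $\Pi$ is the identity and $F(u)=-i|u|^2u$. For NS, $\Pi$ is the Leray projection and $F(u)=-\Pi\operatorname{div}(u\otimes u)$. Let $\mathcal X=L^\infty(0,t;X)$ for CGL, and $\mathcal X=L^\infty(0,t;X)\cap L^2(0,t;X_+)$ for NS.

### 8.1 Proof of Lemma 2.1

Smoothness in $t$ follows from smoothness in $a$, since $S_t^a=S_1^{ta}$.

**The CGL equation.** By Kato's inequality, $|u|$ is a subsolution of the heat equation. Comparison with $e^{-\nu\varepsilon_0^2t}\varphi$ gives global existence and the first bound in (2.2). A solution of the linearised equation satisfies $\partial_t|y|\le\nu\Delta|y|+3\beta|u|^2|y|$, which gives the second.

The heat semigroup is analytic on $X$ [20], so $\nu\mapsto e^{\nu s\Delta}$ is smooth, with derivatives bounded uniformly in $s$. The implicit function theorem, applied to Duhamel's formula, gives smoothness in $(a,u)$. Each derivative solves the linearised integral equation with a source that is polynomial in derivatives of lower order. By induction and Gronwall's inequality, it is bounded by $W$.

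Estimate (2.3) follows from Duhamel's formula and $\|e^{\nu s\Delta}\|_{X\to X_+}\le C(1+s^{-1/2})$. Assertion (iii) holds because $\mathcal T_0$ is dense in $X$.

**The NS system.** The energy identity gives the first bound in (2.2) and $\int_0^\infty\|u\|_+^2ds\le C\|u(0)\|^2$. By Ladyzhenskaya's inequality, a solution of the linearised equation with source $f_1+f_2$ satisfies

$$\|y\|_{\mathcal X}\le C\exp(C\|u(0)\|^2)\big(\|y(0)\|+\|f_1\|_{L^1(X)}+\|f_2\|_{L^2(X_+^*)}\big).\tag{8.1}$$

Without a source, the same computation gives the second bound in (2.2). The linear map $\Pi\Delta$ and the bilinear map $D^2F$ are bounded from $\mathcal X$ to $L^2(X_+^*)$. Smoothness follows from the implicit function theorem in $L^2(X_+)\cap H^1(X_+^*)$, and the bounds on the derivatives follow from (8.1) by induction.

The Ladyzhenskaya and Agmon inequalities give

$$\frac d{ds}\|u\|_+^2\le C\|u\|^2\|u\|_+^4,\qquad\frac d{ds}\|y\|_+^2\le C\|u\|^2\|u\|_+^2\|y\|_+^2+C\|y\|^2\|u\|_+^4,$$

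where $\|u\|_+=\|\nabla u\|$. Multiplying by $s$ and using Gronwall's inequality, we obtain first $s\|u(s)\|_+^2\le W$ and then (2.3).

To prove (iii), note that $u(0)\in X_+$ implies $u\in L^2(0,t;H^2)\subset L^2(0,t;L^\infty)$. The adjoint equation

$$-\dot p=\nu\Pi\Delta p+\beta\Pi\big((u\cdot\nabla)p+(\nabla p)^{T}u\big)$$

then has $p(0)\in X_+$, by the usual $H^1$ estimate. If $p(0)$ annihilates $\mathcal T_0$, its curl is constant. This constant is zero because $p(0)\in H_0^1$. For divergence-free fields in $H^1_0$ we have $\|\nabla p\|_{L^2}=\|\operatorname{curl}p\|_{L^2}$, so $p(0)=0$. ∎

### 8.2 Proof of Lemma 2.2

Put $w_0=S_{t'}(w)+\xi h$ and $u(s)=S_s(w_0)$. Let $U(s,s_0)$ be the propagator of the equation linearised along $u$. Fix a compact set $Q\subset D$ containing the supports of the functions chosen in Step 4.

**Step 1. Interior regularity.** For every $l$,

$$\sup_{0\le s\le t}\|u(s)\|_{C^l(Q)}\le W.\tag{8.2}$$

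For CGL, the solution is bounded by (2.2). Interior parabolic estimates bound $S_{t'}(w)$ in $C^l$ on compact sets. Applied again, with the locally smooth initial datum $w_0$, they give (8.2).

For NS, the identity $S_{t'}^a=S_1^{t'a}$ and Lemma 2.1(ii) give $\|\partial_{t'}S_{t'}(w)\|\le W$. By the estimates for the stationary Stokes problem, $\|w_0\|_{H^2}\le W$. Since $\dot u(s)=U(s,0)\dot u(0)$, we get $\|u(s)\|_{H^2}\le W$ on $[0,t]$ in the same way. The velocity is thus bounded, and we can bootstrap in the interior, before and after the kick, with the vorticity equation and $\Delta u=\nabla^\perp\operatorname{curl}u$, as in [17]. All the interior estimates are polynomial in the preceding bounds.

**Step 2. Oscillating solutions.** We regard $u$ as $\mathbb R^2$-valued and extend all real multilinear operations to $\mathbb C^2$-valued functions. Let $e_\theta=e^{\mathrm iN\theta\cdot x}$, with $\theta\ne0$. An *envelope* is a smooth function supported in $Q$, possibly depending on $N$, $s$ and the data, each of whose $C^l$ norms is bounded by some $W$.

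We claim that, for any envelope $f$ and any $n\ge1$,

$$U(s_0+s,s_0)\Pi(e_\theta f)=e_\theta\,e^{-\nu|\theta|^2N^2s}\sum_{j=0}^nf_j(s)+O(WN^{-n}),\qquad 0\le s\le t-s_0,\tag{8.3}$$

where $(Ns)^{-j}f_j(s)$ are envelopes and the error is measured in the norm of $\mathcal X$. If $\Pi(e_\theta f)=e_\theta f$, one can take $f_0=f$.

For NS we first approximate $\Pi$ by a local operator. We have

$$e_\theta f=\nabla^\perp(e_\theta\psi)+\nabla(e_\theta\pi)-e_\theta(\nabla^\perp\psi+\nabla\pi),\qquad\psi=\frac{f\cdot\theta^\perp}{\mathrm iN|\theta|^2},\quad\pi=\frac{f\cdot\theta}{\mathrm iN|\theta|^2}.$$

Iterating this identity $n$ times gives a differential operator $\Pi_n$, with constant coefficients bounded in $N$, such that $e_\theta\Pi_nf$ is divergence-free and

$$\|\Pi(e_\theta f)-e_\theta\Pi_nf\|\le CN^{-n}\|f\|_{C^n}.$$

For CGL let $\Pi_n$ be the identity. Define

$$\Gamma f=\nu(\Delta+2\mathrm iN\theta\cdot\nabla)f+\beta\,\Pi_nVf,$$

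where $Vf=DF(u)f$ for CGL, $Vf=-(u\cdot\nabla+\mathrm iNu\cdot\theta)f-(f\cdot\nabla)u$ for NS, and $u=u(s_0+s)$. By (8.2), $N^{-1}\Gamma$ maps envelopes to envelopes. For NS, $\Gamma$ preserves the property that $e_\theta f$ is divergence-free.

Set $f_0=\Pi_nf$, or $f_0=f$ in the special case above, and $f_{j+1}(s)=\int_0^s\Gamma f_j$. The main term in (8.3) then solves the linearised equation up to the source $e_\theta e^{-\nu|\theta|^2N^2s}\Gamma f_n$ and the error made in replacing $\Pi$ by $\Pi_n$. Both are $O(WN^{-n-1})$ in $L^1(X)$. Now (2.2) or (8.1) gives (8.3).

**Step 3. Duhamel integrals.** Let $\mathcal I(f)=\int_0^tU(t,s)\Pi f(s)\,ds$. For an envelope $f(s)$ and any $n$,

$$\mathcal I(e^{-cN^2s}e_\theta f)=O(WN^{-n}),\qquad\mathcal I(e^{-cN^2s}f)=O(WN^{-2}),\tag{8.4}$$

$$\mathcal I(e^{-cN^2s}g)=\frac1{cN^2}U(t,0)g+O(WN^{-4}).\tag{8.5}$$

For the first relation, use (8.3) when $s\le t/2$, and the smallness of the source when $s\ge t/2$. The second is immediate. The third follows from $\|U(t,s)g-U(t,0)g\|\le Ws$, which holds by Duhamel's formula since $g\in\mathcal T$.

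**Step 4. Resonance.** We construct $\psi_1\in\mathcal T$ and $\psi_2\in\mathcal T_0$, with $\|\psi_i\|_{C^l}\le C_lN^l$, such that for all $n$

$$D^{j+1}S_t(w_0)[\psi_1,\dots,\psi_1,\psi_2]=O(WN^{-n}),\qquad0\le j<\gamma,\tag{8.6}$$

$$\frac1{\gamma!}D^{\gamma+1}S_t(w_0)[\psi_1,\dots,\psi_1,\psi_2]=\frac\beta{\nu N^2}DS_t(w_0)g+O(WN^{-3}).\tag{8.7}$$

Put $y_i(s)=U(s,0)\psi_i$. Each $\psi_i$ will be a finite sum of terms $e_\theta f=\Pi(e_\theta f)$, so (8.6) for $j=0$ follows from (8.3). Note also that the terms with $j\ge1$ in (8.3) add up to $N^{-1}e^{-cN^2s}e_\theta$ times an envelope.

*The NS system.* Write $g=\nabla^\perp\operatorname{div}f$. Then $g=\operatorname{div}\Sigma$ for the symmetric matrix $\Sigma_{jl}=\partial_j^\perp f_l+\partial_l^\perp f_j$. With $\theta_1=(1,0)$, $\theta_2=(0,1)$ and $\theta_3=(\frac35,\frac45)$, we can write

$$\Sigma=\sum_j\phi_j\,\theta_j^\perp\otimes\theta_j^\perp,\qquad\phi_j\in C_c^\infty(D).$$

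Take $\chi\in C_c^\infty(D)$ equal to $1$ on the supports of the $\phi_j$, and set

$$\psi_1=\frac1N\sum_j\nabla^\perp\big(\chi\sin(N\theta_j\cdot x)\big),\qquad\psi_2=\frac2{N^2}\sum_j\nabla^\perp\operatorname{div}\big(\phi_j\theta_j\cos(N\theta_j\cdot x)\big).$$

Their leading terms are $\sum\chi\theta_j^\perp\cos(N\theta_j\cdot x)$ and $-2\sum\phi_j\theta_j^\perp\cos(N\theta_j\cdot x)$. We have

$$D^2S_t(w_0)[\psi_1,\psi_2]=-\beta\,\mathcal I\big(\operatorname{div}(y_1\otimes y_2+y_2\otimes y_1)\big).$$

Insert (8.3). The errors are negligible by (8.1), and the oscillating terms by (8.4). The non-oscillating part of $y_1\otimes y_2+y_2\otimes y_1$ is $-2e^{-2\nu N^2s}\Sigma$, up to $N^{-1}e^{-cN^2s}$ times an envelope. So (8.4) and (8.5) give (8.7).

*The CGL equation.* The real-linear map $\phi\mapsto D^3F[1,1,\phi]=-2i(2\phi+\bar\phi)$ is invertible. Let $\phi$ be the preimage of $g$, take a real $\chi\in C_c^\infty(D)$ equal to $1$ on its support, and set

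$$\psi_1=\chi\cos(Nx_1),\qquad\psi_2=48\,\phi\cos(2Nx_1).$$

The second derivative in (8.6) is $\beta\,\mathcal I(D^2F(u)[y_1,y_2])$. After inserting (8.3), its source contains only the frequencies $\pm N$ and $\pm3N$. So (8.6) follows from (8.2) and (8.4).

The third derivative equals

$$\beta\,\mathcal I\big(D^3F[y_1,y_1,y_2]+D^2F(u)[y_{11},y_2]+2D^2F(u)[y_1,y_{12}]\big),$$

where $y_{jl}(s)=D^2S_s(w_0)[\psi_j,\psi_l]$. By (8.3), $\int_0^t\|y_j\|\,ds\le WN^{-2}$, and hence $\sup_s\|y_{jl}\|\le WN^{-2}$. The last two terms thus contribute $O(WN^{-4})$.

The mean value of $\cos^2x\cos2x$ is $\frac14$. So the non-oscillating part of $D^3F[y_1,y_1,y_2]$ is $12e^{-6\nu N^2s}g$, up to $N^{-1}e^{-cN^2s}$ times an envelope. Again (8.4) and (8.5) give (8.7).

**Step 5. Conclusion.** Set

$$h_N=h+N^{-b}\psi_1,\qquad g_N=N^{2+\gamma b}\psi_2.$$

Then $h_N\to h$ in $C^{b-1}$. Expand $DS_t(w_0+\xi N^{-b}\psi_1)g_N$ to order $\gamma$ in $\xi N^{-b}$. By Lemma 2.1(ii), the remainder is $O(WN^{2-b})$. Since $b\ge3$, relations (8.6) and (8.7) yield

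$$\|\mathcal E_N\|\le WN^{-1}.$$

Lemma 2.1(ii) also gives $\|D^j\mathcal E_N\|\le WN^{2+\gamma b}$ for every $j$, with $W$ depending on $j$. On segments of unit length we apply the interpolation inequality

$$\|f\|_{C^1}\le C_j\|f\|_{C^0}^{1-1/j}\|f\|_{C^j}^{1/j}$$

with $j=2(3+\gamma b)$. This gives (2.4). ∎
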